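\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Be}{\mathrm{Bessel}_{\beta,a}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Hard edge limits of the chiral Gaussian $\beta$-ensemble\\ with an arbitrary source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For general $\beta>0$ the chiral Gaussian ensemble with a source is defined by a Brownian evolution. We give a recursive construction of this ensemble, which answers a question left open by Forrester, and use it to determine the hard edge limits. With no assumption on the source, convergence of the scaled averaged characteristic polynomial is shown to imply convergence of the smallest eigenvalues, to a point process determined by the limiting function. Every sequence of sources has, after scaling, a subsequence to which this applies. The limit is either the Bessel $\beta$-process or a member of a family indexed by Laguerre--P\'olya functions. That family contains a hard edge Pearcey process for every $\beta>0$, describing the closing of the gap at the chiral phase transition.
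\end{abstract}

\section{Introduction}

The averaged characteristic polynomial is often the easiest quantity to compute in a random matrix ensemble, and its scaling limits serve as a guide to those of the eigenvalues. For example, let $X$ be an $n\times p$ Gaussian matrix with real ($\beta=1$), complex ($\beta=2$) or quaternion ($\beta=4$) entries of unit mean square, and put $a=n-p\ge0$. Then $\la\det(s+X^\dagger X)\ra$ is the Laguerre polynomial $p!\,L_p^a(-s)$, and so
\begin{equation}\label{MH}
\lim_{p\to\infty}\frac{\la\det(s/p+X^\dagger X)\ra}{\la\det X^\dagger X\ra}={}_0F_1(a+1;s).
\end{equation}
The eigenvalues $x_j$ of $X^\dagger X$ have a limit on the same scale. Their PDF makes sense for all $\beta>0$ and $a>-1$. Ram\'irez and Rider \cite{RR09} used the bidiagonal model of \cite{DE02} to prove that $\{px_j\}$ converges to a point process, which we denote $\Be$.

Now add to $X$ a fixed matrix $X_0$, whose squared singular values $m_1,\dots,m_p$ are called the source. Forrester \cite{Fo13} defined the resulting chiral ensemble for general $\beta>0$, and showed from a duality of Desrosiers \cite{De09} that
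\begin{equation}\label{Fo}
\Big\la\prod_{j=1}^p(s+x_j)\Big\ra=\frac{e^{-s}}{\Gamma(a+1)}\int_0^\infty u^ae^{-u}\,{}_0F_1(a+1;su)\prod_{l=1}^p(u+m_l)\,du .
\end{equation}
Scaling limits are again easy to read off. If every $m_l=p$, and $s$ is replaced by $s/\sqrt p$, the normalized average tends to a multiple of
\begin{equation}\label{Pe}
\int_0^\infty u^ae^{-u^2/2}\,{}_0F_1(a+1;su)\,du .
\end{equation}
This is the critical point of the random matrix model of the chiral phase transition \cite{JV96,BH98}, at which a gap opens at the origin. For $\beta=2$ the eigenvalues are known to converge there to the determinantal hard edge Pearcey process \cite{KMW11,FL16}. For other $\beta$ neither determinants nor the bidiagonal model are available. As far as we know, the existence of a limiting process has been open even for real matrices.

Our aim is to show that at the hard edge the averaged characteristic polynomial determines the limit of the eigenvalues, for every $\beta>0$, $a>-1$ and every sequence of sources. Precisely, suppose that the integral in (\ref{Fo}), with $s$ replaced by $s/L$ and normalized to equal $1$ at $s=0$, converges locally uniformly to a nonconstant function $\Phi$. Then $\{Lx_j\}$ converges to a point process which depends only on $\beta$, $a$ and $\Phi$ (Theorem \ref{Tmain}). The hypothesis can always be met along a subsequence by the choice of $L$, and we list the possible $\Phi$. The function (\ref{MH}) always gives $\Be$, and (\ref{Pe}) gives a hard edge Pearcey process for general $\beta$.

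The main tool is a recursive construction of the ensemble (Theorem \ref{Trec}). The Appendix of \cite{Fo13} gives such a construction for the Gaussian ensemble with a source, and records that none is known in the chiral case. The entries of the source can be inserted in any order, so any one of them can be taken last. This lets us exchange one source for another an entry at a time, as in Lindeberg's proof of the central limit theorem.

In Section 2 we define the ensemble and classify the limits of (\ref{Fo}). Section 3 gives the recursive construction. In Section 4 we show that the averaged characteristic polynomial controls the random one, uniformly in $p$ and in the source, and in Section 5 we estimate the effect of changing the source. The limit theorem is proved in Section 6, which ends with the critical point and a discussion of related work.

\section{The chiral Gaussian ensemble with a source}

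\subsection{Brownian evolution}

Fix $\beta>0$ and $a>-1$, and put $\theta=\beta/2$. Constants may depend on $\beta$ and $a$ throughout. For $t>0$ and $\vec m\in[0,\infty)^p$, let $\Ch_a(\vec m;t)$ denote the ensemble on $(0,\infty)^p$ with PDF
\begin{equation}\label{pdf}
\frac1C\prod_{j=1}^px_j^{\theta(a+1)-1}e^{-\theta(x_j+m_j)/t}\prod_{j<k}|x_k-x_j|^\beta\;
{}_0\mathcal F_1^{(1/\theta)}\big(\theta(a+p);\theta\vec x/t;\theta\vec m/t\big).
\end{equation}
Here ${}_0\mathcal F_1$ is the hypergeometric function of two sets of variables based on Jack polynomials, and $C$ does not depend on $\vec m$ \cite[\S4]{Fo13}. In the classical cases this is the eigenvalue PDF of $(X_0+\sqrt tX)^\dagger(X_0+\sqrt tX)$. We call $t$ the variance.

We use (\ref{pdf}) through the known integration formula for Jack polynomials (\cite{BF97}; see \cite[\S5.2]{Fo13}). It says that for every symmetric polynomial $f$,
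\begin{equation}\label{mom}
\la f\ra_{\Ch_a(\vec m;t)}=(e^{t\cL_{p,a}}f)(\vec m),\qquad
\cL_{p,a}=\sum_{i=1}^p\Big(\frac{x_i}\theta\partial_i^2+(a+1)\partial_i+\sum_{j\ne i}\frac{2x_i}{x_i-x_j}\partial_i\Big).
\end{equation}
The operator $\cL=\cL_{p,a}$ lowers degree, so the exponential is a finite sum. In terms of the coefficients of
$$P(s)=\prod_{j=1}^p(s+x_j)$$
it is a second order operator with polynomial coefficients.

The case $p=1$ is a non-central chi-squared distribution. For $d,\mu\ge0$ let $\chi[d,\mu]$ be the law of $\eta\ge0$ with
$$\la e^{-z\eta}\ra=(1+z/\theta)^{-\theta d}\exp\Big(-\frac{\mu z}{1+z/\theta}\Big).$$
It is additive in $(d,\mu)$, and its $k$-th cumulant is $(k-1)!\,\theta^{1-k}(d+k\mu)$. For polynomial $f$,
\begin{equation}\label{besq}
\la f(t\eta)\ra_{\eta\in\chi[d,\mu/t]}=\exp\big(t(\theta^{-1}\mu\partial_\mu^2+d\,\partial_\mu)\big)f(\mu).
\end{equation}

By (\ref{mom}) and (\ref{besq}), $\sum x_j/t$ has the law $\chi[p(p+a),\sum m_j/t]$. It has an exponential moment, so the averages (\ref{mom}) determine the ensemble. Hence (\ref{pdf}) is the transition density of a Markov process $\vec x(t)$. By (\ref{mom}) the increments of the coefficients of $P$ over time $t$ have fourth moments $O(t^2)$, so the paths can be taken continuous. Also $f(\vec x(t))-\int_0^t\cL f$ is a martingale for each symmetric polynomial $f$. Thus It\^o's formula holds, with generator $\cL$, for smooth functions of the coefficients of $P$. This is the standard argument for polynomial diffusions \cite{FiL16}, and collisions between eigenvalues play no role in it.

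\subsection{Limits of the averaged characteristic polynomial}

With $G=P'/P$, a direct calculation gives
\begin{equation}\label{LP}
\cL\log P=sG^2+aG+(1-1/\theta)(sG)',\qquad \cL P=sP''+(a+1)P'.
\end{equation}
By the second formula, $h_t(s;\vec m):=\la P(s)\ra$ is a polynomial in $s$ of degree $p$ with nonnegative coefficients. It is given by (\ref{Fo}), which for general $t$ reads
\begin{equation}\label{h}
h_t(s;\vec m)=\frac{t^{a+1}e^{-s/t}}{\Gamma(a+1)}\int_0^\infty u^ae^{-tu}\,{}_0F_1(a+1;su)\prod_{l=1}^p(t^2u+m_l)\,du .
\end{equation}
We therefore label the ensemble by its {\it symbol}
$$\phi(u)=e^{-tu}\prod_{l=1}^p(u+b_l),\qquad b_l=m_l/t^2,$$
taken up to a constant factor, and write $\la\cdot\ra_\phi$ for averages. We allow $p=0$. A symbol is log-concave on $(0,\infty)$. Let $\nu$ be the probability measure proportional to $u^a\phi(u)\,du$, and put
\begin{equation}\label{Phi}
\Phi(s)=e^{s/t}\frac{\la P(s)\ra_\phi}{\la P(0)\ra_\phi}=\int{}_0F_1(a+1;su)\,d\nu(u).
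\end{equation}
Multiplying the eigenvalues by $L$ replaces $(t,\vec m)$ by $(Lt,L\vec m)$, $\phi(u)$ by $\phi(Lu)$, and $\Phi(s)$ by $\Phi(s/L)$. So the scaling can be absorbed into the symbol.

\begin{proposition}\label{Plim}
(i) If a symbol satisfies
\begin{equation}\label{U}
\phi'(U)/\phi(U)\le-1/U
\end{equation}
for some $U>0$, then $\int e^{u/(2U)}d\nu\le C(U)$. A family of symbols whose measures are tight on $[0,\infty)$ satisfies (\ref{U}) with a common $U$.

(ii) For a sequence of symbols $\phi_n$, the functions $\Phi_n$ converge locally uniformly in $\mathbb C$ to a nonconstant $\Phi$ if and only if $\nu_n$ converges weakly to a probability measure $\nu$ on $(0,\infty)$. Then $\Phi$ is the integral in (\ref{Phi}), and it determines $\nu$.

(iii) In this case either $\nu$ is a point mass and $t_n\to\infty$, or $\nu$ is proportional to $u^a\phi(u)\,du$ with
\begin{equation}\label{LPf}
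\phi(u)=u^ke^{-\gamma u-\delta u^2/2}\prod_{l\ge1}(1+c_lu)e^{-c_lu},
\end{equation}
where $k\in\mathbb Z_{\ge0}$, $\gamma\in\mathbb R$, $\delta\ge0$, $c_l\ge0$ and $\sum c_l^2<\infty$. In the second case $\phi_n'(1)/\phi_n(1)$ and the measures $\sigma_n=\sum_l(1+b_l)^{-2}\delta_{b_l}$ on $[0,\infty]$ converge, to limits determined by $\nu$. Every point mass occurs, as does every (\ref{LPf}) with $u^a\phi$ integrable.
\end{proposition}

\noindent{\it Proof.}
(i) By log-concavity, (\ref{U}) gives $\phi(u)\le e^{2-u/U}\phi(w)$ for $u\ge2U$ and $w\in[U,2U]$. Integrating against $w^a\,dw$ gives the first claim. If (\ref{U}) fails, then $e^{u/U}\phi(u)$ increases on $(0,U]$, and so
$$\nu([U/2,U])\ge e^{-1}(2^{a+1}-1)\,\nu([0,U/2]).$$
In a tight family this is impossible for large $U$.

(ii) Convergence of $\nu_n$ implies that of $\Phi_n$ by (i). Conversely, convergence of $\Phi_n$ gives convergence of the moments of $\nu_n$. By (i), $\nu_n$ then tends to a measure $\nu\ne\delta_0$ on $[0,\infty)$ which is determined by its moments. Suppose $\nu$ has an atom at $0$, and normalize $\phi_n$ so that $u^a\phi_n$ is the density. For small $\epsilon$ and large $n$ we have $\phi_n\ge c\epsilon^{-(a+1)}$ somewhere in $(0,\epsilon)$, and $\phi_n\ge c$ somewhere in a fixed interval $[u_1,u_2]$ with $u_1>0$. Here $c>0$ does not depend on $\epsilon$. Log-concavity gives $\phi_n\ge c\epsilon^{-(a+1)/2}$ on $[u_1/4,u_1/2]$, which contradicts the normalization.

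(iii) The measure $\nu_n$ is a mixture of gamma distributions of rate $t_n$, so its variance is at least its mean divided by $t_n$. Thus a point mass in the limit forces $t_n\to\infty$.

Suppose $\nu$ is not a point mass. On each compact subinterval of $(0,\infty)$ we have $(\log\phi_n)''\le-c\,\sigma_n([0,\infty])$. The masses of the $\sigma_n$ are therefore bounded, as otherwise $\nu_n$ would concentrate. Next,
$$(\log\phi_n)'(u)=(\log\phi_n)'(1)-(u-1)\int\frac{1+b}{u+b}\,d\sigma_n(b).$$
So $(\log\phi_n)'(1)$ is bounded, as otherwise $\nu_n$ would leave every compact subinterval. Along a subsequence both $(\log\phi_n)'(1)$ and $\sigma_n$ converge. The limit of $\sigma_n$ has the form $\sum_l(1+b_l)^{-2}\delta_{b_l}$ together with an atom at $\infty$. Integrating gives (\ref{LPf}), with $\delta$ the mass of this atom. The two limits are determined by $\nu$, by uniqueness for the Stieltjes transform, so the whole sequence converges.

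For the last claim we use a fact which will recur. If symbols converge pointwise on $(0,\infty)$ to a positive $\phi$ with $u^a\phi$ integrable, then their measures converge, since log-concavity supplies a bound $Ce^{-cu}$. Now truncate the product in (\ref{LPf}), and replace $e^{-\delta u^2/2}$ by $(1+u\sqrt{\delta/n})^ne^{-u\sqrt{\delta n}}$. For large $n$ the result decreases somewhere, so it has $t>0$ and is a symbol. The point mass at $u_*$ arises from $u^ne^{-nu/u_*}$.
\hfill$\square$

\medskip
Any sequence of ensembles can be scaled so that $\nu_n$ has mean $1$. By (i), a subsequence of $\Phi_n$ then has a nonconstant limit.

\section{A recursive construction of the chiral $\beta$-ensemble with a source}

Put $\kappa=1/t$. Given $0<x_1<\dots<x_p$ and a new entry $m_{p+1}=t^2b$ of the source, we define $p+1$ new points in two steps.

First take independent $g_j\in\chi[1,0]$, and define $R$, $Q$ and $y_1<\dots<y_p$ by
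\begin{equation}\label{row}
R(s)=\kappa+\sum_{j=1}^p\frac{g_j}{s+x_j},\qquad Q(s)=tR(s)P(s)=\prod_{j=1}^p(s+y_j).
\end{equation}
With $y_0=0$ we have $y_0<x_1<y_1<\dots<x_p<y_p$. Hence the coefficients $\omega_j$ in
\begin{equation}\label{om}
\frac1{sR(s)}=\sum_{j=0}^p\frac{\omega_j}{s+y_j}
\end{equation}
are positive. Second, put $d_0=a+1$ and $d_1=\dots=d_p=1$. Take conditionally independent $\eta_j\in\chi[d_j,b\,\omega_j]$, and define
\begin{equation}\label{col}
W(s)=\kappa+\sum_{j=0}^p\frac{\eta_j}{s+y_j},\qquad P^+(s)=t\,sW(s)Q(s)=\prod_{j=1}^{p+1}(s+x_j^+).
\end{equation}
Then $0<x_1^+<y_1<\dots<y_p<x_{p+1}^+$. In the classical cases (\ref{row}) appends a row of mean zero to the matrix, and (\ref{col}) appends a column whose mean lies in the new row.

\begin{theorem}\label{Trec}
Let $\beta>0$ and $a>-1$. If $\vec x$ is drawn from $\Ch_a(m_1,\dots,m_p;t)$, then $\vec y$ has the law $\Ch_{a+1}(m_1,\dots,m_p;t)$, and $\vec x^{\,+}$ has the law $\Ch_a(m_1,\dots,m_{p+1};t)$.
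\end{theorem}

\noindent{\it Proof.}
We reduce the statement to operator identities of degree at most two in $1/\beta$. These can then be checked at the three classical values.

Let $\beta\in\{1,2,4\}$, $a\in\mathbb Z_{\ge0}$ and $n=p+a$. Let $Y$ be an $n\times p$ matrix. Form $Y'$ by appending a row $v$ to $Y$, and $Y^+$ by appending a column $w$ to $Y'$. Let $P,Q,P^+$ be formed from the squared singular values of $Y,Y',Y^+$. The formula for a rank one perturbation gives
\begin{align*}
Q/P&=1+v(s+Y^\dagger Y)^{-1}v^\dagger=:1+\sum_{j=1}^p\frac{\xi_j}{s+x_j},\\
P^+/(sQ)&=1+w^\dagger(s+Y'Y'^\dagger)^{-1}w=:1+\sum_{j=0}^p\frac{\xi'_j}{s+y_j}.
\end{align*}
Let $\mathcal R$ be the ring of polynomials in the coefficients of $(P,Q)$, and $\mathcal R^+$ the same for $(Q,P^+)$. In each case the non-leading coefficients are algebraically independent functions of the matrices. With $A=Y^\dagger Y$, the ring $\mathcal R$ contains and is generated by the functions $\Tr A^k$ and $vA^kv^\dagger$. The same holds for $\mathcal R^+$ with $Y'Y'^\dagger$ and $w^\dagger$ in place of $A$ and $v$.

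Let $\Delta_Y,\Delta_v,\Delta_w$ be $1/(2\beta)$ times the Laplacians in $Y,v,w$, and put $\Delta_{Y'}=\Delta_Y+\Delta_v$. On $\mathcal R$ and $\mathcal R^+$ respectively,
\begin{equation}\label{Dvw}
\Delta_v=\sum_{j=1}^p\Big(\frac{\xi_j}\theta\partial_{\xi_j}^2+\partial_{\xi_j}\Big),\qquad
\Delta_w=\sum_{j=0}^p\Big(\frac{\xi'_j}\theta\partial_{\xi'_j}^2+d_j\partial_{\xi'_j}\Big),
\end{equation}
and these preserve the two rings. To treat $\Delta_Y$, put $\dot A=X^\dagger Y+Y^\dagger X$ with $X$ as in the Introduction. For Hermitian $B,B'$, and with $\mathrm{Tr}$ the real part of the trace,
\begin{gather*}
\la\dot AB\dot A\ra=(\Tr B)A+(\Tr AB)I+(2/\beta-1)(AB+BA),\\
\la\Tr(B\dot A)\,\Tr(B'\dot A)\ra=(4/\beta)\Tr BAB',\qquad\la X^\dagger X\ra=nI.
\end{gather*}
Applying these to the generators and to products of two generators shows that $\Delta_Y$ preserves $\mathcal R$. The same calculation, transposed, shows that $\Delta_{Y'}$ preserves $\mathcal R^+$. Moreover all four operators are of second order and lower the degree, and their coefficients are affine in $a$ and $1/\beta$. We use these affine expressions to define the operators for all $a$ and $\beta$. Then (\ref{Dvw}) remains true.

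Setting $v=0$ is the substitution $Q=P$, which we denote $J$. Setting $w=\sqrt{m_{p+1}}\,e_{n+1}$ is the substitution $P^+=sQ+m_{p+1}P$, because the last diagonal entry of $(s+Y'Y'^\dagger)^{-1}$ is $P/(sQ)$. We denote it $J^+:\mathcal R^+\to\mathcal R$. For matrices it is immediate that
\begin{gather*}
[\Delta_Y,\Delta_v]=0,\qquad J\Delta_Y=\cL_{p,a}J\qquad\text{on }\mathcal R,\\
[\Delta_{Y'},\Delta_w]=0,\qquad J^+\Delta_{Y'}=(\Delta_Y+\Delta_v)J^+\qquad\text{on }\mathcal R^+ .
\end{gather*}
Likewise $\Delta_Y+\Delta_v=\cL_{p,a+1}$ on functions of $Q$, and $\Delta_{Y'}+\Delta_w=\cL_{p+1,a}$ on functions of $P^+$. Each of these six identities is polynomial in $a$, and of degree at most two in $1/\beta$. They therefore hold for all $a$ and $\beta$.

It follows that for polynomials $f$ in the coefficients of $Q$, and $f^+$ in those of $P^+$,
$$Je^{t\cL_{p,a+1}}f=e^{t\cL_{p,a}}Je^{t\Delta_v}f,\qquad
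JJ^+e^{t\cL_{p+1,a}}f^+=e^{t\cL_{p,a}}\,(Je^{t\Delta_v})(J^+e^{t\Delta_w})f^+ .$$
By (\ref{Dvw}) and (\ref{besq}), $Je^{t\Delta_v}$ averages over the step (\ref{row}). Similarly $J^+e^{t\Delta_w}$ averages over (\ref{col}), since $J^+$ sets $\xi'_j=m_{p+1}\omega_j/t$. Now evaluate at $P=\prod_{l\le p}(s+m_l)$. The substitution $JJ^+$ is $P^+=(s+m_{p+1})P$. So by (\ref{mom}), $\vec y$ and $\vec x^{\,+}$ have the moments of the stated ensembles, and these determine the laws.
\hfill$\square$

\medskip
Thus one pass through (\ref{row})--(\ref{col}) multiplies the symbol by $u+b$, and starting from $P=1$ we generate the ensemble. When $b=0$ the step (\ref{col}) depends only on $\vec y$, and it takes $\Ch_{a+1}(\vec m;t)$ to $\Ch_a(\vec m,0;t)$.

The Gaussian recursion of \cite{Fo13} is equivalent to a recurrence of Guhr and Kohler \cite{GK02} for ${}_0\mathcal F_0$. In the chiral case we can read off the analogous recurrence from Theorem \ref{Trec}.

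\begin{corollary}
For almost every $\vec x^{\,+}$,
$${}_0\mathcal F_1^{(1/\theta)}\big(\theta(a+p+1);\vec x^{\,+};(\vec m,m_{p+1})\big)=
\Big\la{}_0\mathcal F_1^{(1/\theta)}\big(\theta(a+p);\vec x;\vec m\big)\prod_{j=0}^p{}_0F_1(\theta d_j;m_{p+1}\omega_j\eta_j)\Big\ra,$$
where the average is over $(\vec x,\vec y)$ given $\vec x^{\,+}$, in the construction with zero source and $t=\theta$.
\end{corollary}

\noindent{\it Proof.}
The density of $\chi[d,\mu]$ relative to $\chi[d,0]$ is $e^{-\theta\mu}{}_0F_1(\theta d;\theta^2\mu\eta)$, and $\sum_j\omega_j=t$. So after multiplication by $\exp(-\sum_{l\le p+1}m_l)$, each side is the density of $\vec x^{\,+}$ relative to its law for zero source.
\hfill$\square$

\section{Bounds from the averaged characteristic polynomial}

We describe a configuration by
$$\ell(s)=\kappa s+\sum_j\log(1+s/x_j),\qquad S(s)=\ell'(s)=\kappa+\sum_j\frac1{s+x_j}.$$
Thus $e^{\ell(s)}$ is the random counterpart of $\Phi(s)$. The next result compares the two with no loss in $p$.

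\begin{proposition}\label{Pmart}
Let $\Phi$ belong to $\Ch_a(\vec m;t)$, and let $s>s'\ge0$ and $a'\ge a+2/\theta$. Then
\begin{equation}\label{two}
\la\ell(s)-\ell(s')\ra_{\Ch_a(\vec m;t)}\ge\log\frac{\Phi(s)}{\Phi(s')},\qquad
\la e^{\ell(s)}\ra_{\Ch_{a'}(\vec m;t)}\le\Phi(s).
\end{equation}
\end{proposition}

\noindent{\it Proof.}
For $0\le\tau<t$ put $H_s=h_{t-\tau}(s;\vec x)$, so that $(\partial_\tau+\cL_{p,a})H_s=0$. By (\ref{h}), $r_i(s):=\partial_i\log H_s$ is an average of $1/((t-\tau)^2u+x_i)$ over $u$. Raising $s'$ to $s$ multiplies the weight in this average by ${}_0F_1(a+1;su)/{}_0F_1(a+1;s'u)$. This ratio increases with $u$, because $\log{}_0F_1(a+1;e^y)$ is convex in $y$. Hence
$$0\le r_i(s)\le r_i(s')\le1/x_i .$$
It follows that
$$(\partial_\tau+\cL_{p,a})\log\frac{H_s}{H_{s'}}=\frac1\theta\sum_ix_i\big(r_i(s')^2-r_i(s)^2\big)\ge0 .$$
For $s'>0$ we have $1\le H_s/H_{s'}\le(s/s')^p$, so the logarithm is a bounded submartingale along $\vec x(\tau)$. Letting $\tau\to t$ gives the first inequality. The case $s'=0$ follows by monotone convergence.

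Next let $Z=H_s/H_0$, so that $\partial_iZ\le0$. Since $\cL_{p,a'}=\cL_{p,a}+(a'-a)\sum_i\partial_i$,
$$(\partial_\tau+\cL_{p,a'})Z=\sum_i\Big(a'-a-\frac2\theta x_ir_i(0)\Big)\partial_iZ\le0 .$$
So $Z$ is a nonnegative supermartingale for the process with parameter $a'$. It starts at $e^{-s/t}\Phi(s)$ and tends to $P(s)/P(0)$ as $\tau\to t$. Fatou's lemma gives the second inequality.
\hfill$\square$

\begin{corollary}\label{Cb}
Let $k_0=\lceil2/\theta\rceil$. For every symbol $\phi$ and every $s\ge1$,
\begin{gather}
\la e^{S(1)}\ra_\phi\le e^{k_0}\Phi(1),\label{expm}\\
\big\la\,|\ell(s)-\ell(1)-\log\Phi(s)|\,\big\ra_\phi\le2+2k_0\log s+\log\Phi(1).\label{loc}
\end{gather}
\end{corollary}

\noindent{\it Proof.}
Apply the step (\ref{row}) $k_0$ times. This gives a sample of $\Ch_{a+k_0}(\vec m;t)$, whose function $\ell$ we denote $\tilde\ell$. By interlacing, each step lowers $\sum_jf(x_j)$ by at most $f(0)$ when $f\ge0$ is decreasing. Hence
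$$S(1)\le k_0+\tilde\ell'(1)\le k_0+\tilde\ell(1),\qquad\ell(s)-\ell(1)\le k_0\log s+\tilde\ell(s).$$
With (\ref{two}), the first gives (\ref{expm}). The second shows that $V=\ell(s)-\ell(1)-\log(s^{k_0}\Phi(s))$ has $\la e^V\ra\le1$. Also $\la V\ra\ge-k_0\log s-\log\Phi(1)$ by (\ref{two}). Since $|V|\le2e^V-V$, we obtain (\ref{loc}).
\hfill$\square$

\medskip
To a configuration we attach a finite measure on $[0,1]$ and its moments,
$$\Xi=\kappa\delta_0+\sum_j\frac1{1+x_j}\,\delta_{1/(1+x_j)},\qquad q_k=\int r^{k-1}\,d\Xi(r)\quad(k\ge1).$$
Up to sign the $q_k$ are the Taylor coefficients of $S$ at $s=1$, and $0\le q_k\le q_1=S(1)$. Convergence of all the $q_k$ is equivalent to weak convergence of $\Xi$. It implies convergence of $\ell(s)-\ell(1)$ for $s>0$, and vague convergence of $\sum_j\delta_{x_j}$ on $[0,\infty)$.

Let $\cQ$ be the ring of polynomials in $q_1,q_2,\dots$. By (\ref{expm}) and Proposition \ref{Plim}(i), for each $F\in\cQ$ the average $\la|F|\ra_\phi$ is bounded over all symbols satisfying (\ref{U}) with a given $U$.

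\section{Changing the source}

\subsection{Moving one entry}

\begin{proposition}\label{Pmove}
Let $\phi_n$ be symbols whose measures converge to a probability measure on $(0,\infty)$, and let $b_n,\tilde b_n\ge0$ with $\tilde b_n-b_n\to0$. Then the ensembles with symbols $(u+b_n)\phi_n$ and $(u+\tilde b_n)\phi_n$ can be coupled so that $|\tilde q_k-q_k|\le2$ and $\tilde q_k-q_k\to0$ in probability, for each $k$.
\end{proposition}

\noindent{\it Proof.}
Say $\tilde b_n\ge b_n$. Apply Theorem \ref{Trec} to one sample with symbol $\phi_n$, using the same $g_j$ for both. By interlacing, a pass through (\ref{row})--(\ref{col}) changes each $q_k$ by at most $1$. By additivity we may take $\tilde\eta_j-\eta_j\in\chi[0,(\tilde b_n-b_n)\omega_j]$.

The differences $\tilde q_k-q_k$ are fixed multiples of the Taylor coefficients of $\log(\tilde W/W)$ at $s=1$. For each of $W$ and $\tilde W-W$, all Taylor coefficients are bounded in modulus by the value at $s=1$. So it suffices to show that $(\tilde W-W)(1)/W(1)\to0$ in probability. By (\ref{om}) the numerator has conditional mean $(\tilde b_n-b_n)/R(1)$. The denominator is at least $\eta_0$, which stochastically dominates $\chi[a+1,0]$.

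It remains to bound $R(1)$ below in probability. The ratio $R(1)/S(1)$ is a convex combination of $1$ and the $g_j$. By Jensen's inequality its Laplace transform is at most $(1+z/\theta)^{-\theta}$, so it is bounded below in probability. Finally $\ell(s)-\ell(1)\le sS(1)$, while $\lim_n\log\Phi_n(s)\ge c\sqrt s$ for large $s$. So (\ref{loc}) gives $\limsup_n\Pr(S(1)<1/s)=O(s^{-1/2}\log s)$.
\hfill$\square$

\subsection{Inserting one large entry}

Put $E_c(u)=(1+cu)e^{-cu}$. Multiplying a symbol by $E_c$ inserts the entry $b=1/c$ and raises $t$ by $c$. We now show that the two effects cancel to first order in $c$, and that the second order term does not involve $p$ or $t$ explicitly.

\begin{proposition}\label{Pexp}
There is a linear map $\cB:\cQ\to\cQ$, depending only on $\beta$ and $a$, such that for $F\in\cQ$, $0<c\le1$ and any symbol satisfying (\ref{U}),
\begin{equation}\label{exp}
\la F\ra_{\phi e^{-cu}}=\la F\ra_\phi+O(c),\qquad
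\la F\ra_{\phi E_c}=\la F\ra_\phi+c^2\la\cB F\ra_\phi+O(c^3).
\end{equation}
The implied constants depend only on $F$ and $U$.
\end{proposition}

\noindent{\it Proof.}
First we vary $t$ with $\vec b$ fixed. The ensemble is then $\kappa^{-2}\vec x(\kappa)$, where the process starts from $\vec b$. It\^o's formula gives
$$-\frac d{dt}\la F\ra_\phi=\la\cA F\ra_\phi,\qquad\cA=\cL-2\kappa\sum_ix_i\partial_i+\kappa^2\partial_\kappa .$$
By (\ref{LP}), $\cA$ is the second order operator under which $S(s)$ has drift, and $S(s),S(s')$ have covariance,
\begin{equation}\label{A}
\partial_s\big(sS^2+aS+(1-1/\theta)(sS)'\big),\qquad\frac2\theta\sum_j\frac{x_j}{(s+x_j)^2(s'+x_j)^2}.
\end{equation}
The Taylor coefficients of these at $s=s'=1$ lie in $\cQ$. So $\cA$ acts on $\cQ$, independently of $p$ and $t$. Condition (\ref{U}) persists when $t$ is raised. This gives the first estimate in (\ref{exp}), and by iteration
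\begin{equation}\label{time}
\la F\ra_{\phi e^{-cu}}=\big\la F-c\cA F+\tfrac12c^2\cA^2F\big\ra_\phi+O(c^3).
\end{equation}

Next we insert $b=1/c$ by Theorem \ref{Trec}. Put $\rho=sR$ and $\Lambda=c\rho W$. Then $P^+/P$ is a constant multiple of $\Lambda$, and so $S^+-S=\Lambda'/\Lambda$. By (\ref{row}) and (\ref{om}),
$$\sum_{j=0}^p\frac{\omega_j}{s+y_j}=\frac1\rho,\qquad\kappa+\sum_{j=0}^p\frac{d_j}{s+y_j}=S+\frac as+\frac{\rho'}\rho .$$
Write $f[s_1,\dots,s_k]$ for a divided difference. From the cumulants of the $\eta_j$, the joint cumulant of $\Lambda(s_1),\dots,\Lambda(s_k)$ given $\vec x$ and $\vec g$ is, for every $k\ge1$,
\begin{equation}\label{cum}
(k-1)!\,(-\theta)^{1-k}\prod_{i=1}^k\rho(s_i)\;\Big(\frac{kc^{k-1}+c^k(\rho S+a\rho/s+\rho')}{\rho}\Big)[s_1,\dots,s_k].
\end{equation}
On writing out the divided difference, the denominators $\rho(s_i)$ cancel. What remains is an antisymmetric power series in the $s_i-1$ divided by the Vandermonde product. Hence the Taylor coefficients of (\ref{cum}) are fixed polynomials in $c$ and the Taylor coefficients of $R$ and $S$. In turn, given $\vec x$, the joint cumulants of $R$ are $(k-1)!\,(-\theta)^{1-k}S[s_1,\dots,s_k]$.

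Let $\vec\zeta$ be a finite list of Taylor coefficients of $\Lambda-1$ at $s=1$. For $\Lambda-1$ the cumulant (\ref{cum}) of order $k$ is divisible by $c^{\max(1,k-1)}$. So, given $\vec x$, each moment of $\vec\zeta$ of order $k$ is a fixed element of $\cQ[c]$ divisible by $c^{\lceil k/2\rceil}$.

A monomial in the increments $q_k^+-q_k$ is a rational function of such a list $\vec\zeta$, analytic for $|\vec\zeta|<1$. By interlacing it is bounded by $1$. It therefore differs from its Taylor polynomial of degree five by at most $C|\vec\zeta|^6$, whether or not $\vec\zeta$ is small. Averaging given $\vec x$, we obtain
\begin{equation}\label{ins}
\la F(\vec q^{\,+})\mid\vec x\ra=F+c\cA_1F+c^2\cA_2F+O\big(c^3(1+q_1)^C\big),
\end{equation}
with fixed linear maps $\cA_1,\cA_2$ on $\cQ$.

Only moments of order one and two contribute to $\cA_1$. By (\ref{cum}), given $\vec x$,
\begin{gather*}
\la\Lambda(s)-1\ra=c\big(sS^2+aS+(sS)'\big),\\
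\la(\Lambda(s)-1)(\Lambda(s')-1)\ra=\frac{2c}\theta\Big(\kappa+\sum_j\frac{x_j}{(s+x_j)(s'+x_j)}\Big)+O(c^2).
\end{gather*}
At $s=s'$ the last bracket is $(sS)'$. Expanding $\log\Lambda$ to second order and differentiating in $s$, we recover the drift and covariance (\ref{A}). Thus $\cA_1=\cA$. Now average (\ref{ins}) over the ensemble with symbol $\phi e^{-cu}$, and use (\ref{time}). The terms of order $c$ cancel, and we obtain (\ref{exp}) with $\cB=\cA_2-\cA^2/2$.
\hfill$\square$

\subsection{Exchanging all the large entries}

\begin{proposition}\label{Plind}
Consider two symbols with a common polynomial factor $\pi$,
$$\phi=\pi(u)e^{-\gamma u}\prod_lE_{c_l}(u),\qquad\tilde\phi=\pi(u)e^{-\tilde\gamma u}\prod_lE_{\tilde c_l}(u).$$
Suppose that all $c_l,\tilde c_l\le\epsilon$, that $\sum c_l^2$ and $\sum\tilde c_l^{\,2}$ are at most $C_0$, and that $\phi'(U)/\phi(U)\le-2/U$. Put
$$D=|\gamma-\tilde\gamma|+\Big|\sum_lc_l^2-\sum_l\tilde c_l^{\,2}\Big|+\epsilon .$$
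If $D\le D_0(U,C_0)$, then $|\la F\ra_\phi-\la F\ra_{\tilde\phi}|\le C(F,U,C_0)\,D$ for each $F\in\cQ$.
\end{proposition}

\noindent{\it Proof.}
We remove the $E_{c_l}$ and insert the $E_{\tilde c_l}$ one at a time. Let $\epsilon_k$ be the parameter used at step $k$. Let $D_k=\sum_{j\le k}\pm\epsilon_j^2$, with a plus sign for an insertion and a minus sign for a removal. We insert when $D_k\le0$ and remove otherwise, until one list is exhausted, and then finish the other list. In this way $|D_k|\le D$ for all $k$.

After $k$ steps the logarithmic derivative at $U$ has changed by $-UD_k+O(U^2C_0\epsilon)$. For small $D$, every intermediate function therefore satisfies (\ref{U}), as does $\tilde\phi$. In particular each has $t>0$ and is a symbol. Write $\la\cdot\ra_k$ for the average after $k$ steps. Proposition \ref{Pexp}, applied to $\cB F$ and to $F$, gives
$$\la\cB F\ra_k-\la\cB F\ra_{k-1}=O(\epsilon_k^2),\qquad
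\la F\ra_k-\la F\ra_{k-1}=(D_k-D_{k-1})\la\cB F\ra_k+O(\epsilon_k^3).$$
Summation by parts bounds the total change of $\la F\ra$ by $C(D+D\sum\epsilon_k^2+\sum\epsilon_k^3)\le CD$. Finally we change $\gamma$ to $\tilde\gamma$, using the first estimate in (\ref{exp}).
\hfill$\square$

\section{Hard edge limits: general $\beta>0$}

Convergence of point processes will mean convergence in law for the vague topology on $[0,\infty)$. This is the same as joint convergence of the $k$ smallest points, with values in $[0,\infty]$, for each $k$. The theorem of Ram\'irez and Rider \cite[Theorem 1]{RR09} says, in our notation, that the ensemble with symbol $u^Ke^{-Ku}$ converges to $\Be$ as $K\to\infty$, for all $\beta>0$ and $a>-1$.

\subsection{Sources with many zero entries}

When $\nu_n$ tends to a point mass the sums $\sum c_l^2$ are unbounded, and Proposition \ref{Plind} does not apply. We first treat this case for sources with many zero entries. We use the test functions
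\begin{equation}\label{Lap}
F=\exp\Big(-\sum_jf(\lambda_j)\Big),\qquad\lambda_j=1/x_j,
\end{equation}
where $f\ge0$ is smooth on $\mathbb R$, vanishes on a neighbourhood of $(-\infty,0]$, and is constant near $+\infty$. These determine convergence of point processes, and they are continuous functions of $\Xi$.

\begin{proposition}\label{Pzero}
Let $\psi_n$ be symbols whose measures converge to $\delta_1$. For $F$ as in (\ref{Lap}),
$$\lim_{K\to\infty}\limsup_{n\to\infty}\big|\la F\ra_{u^K\psi_n}-\la F\ra_{\Be}\big|=0 .$$
The sequence $\psi_n$ may depend on $K$.
\end{proposition}

\noindent{\it Proof.}
All limits are taken with $n\to\infty$ and then $K\to\infty$. By Theorem \ref{Trec}, we may start from the ensemble with symbol $\psi_n$ and parameter $a+K$, and apply the step (\ref{col}) with $b=0$ a total of $K$ times.

Consider first the starting ensemble. The measures of $\psi_n$ for the parameters $a+K$ and $a+K-k_0$ also tend to $\delta_1$, by Proposition \ref{Plim}(i). For fixed $c$ and $s>0$ we have ${}_0F_1(K+c;Ks)\to e^s$. So (\ref{two}) shows that $V=\ell(Ks)-s$ satisfies $\la e^V-1-V\ra\to0$. Hence $\ell(Ks)\to s$ in probability. Now
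$$2\ell(K)-\ell(2K)=\sum_j\log\Big(1+\frac{K^2\lambda_j^2}{1+2K\lambda_j}\Big),\qquad0\le KS(0)-\ell(K)\le\frac{K^2}2\sum_j\lambda_j^2 .$$
Therefore, in probability,
\begin{equation}\label{dust}
K^2\sum_j\lambda_j^2\to0,\qquad KS(0)=K\Big(\kappa+\sum_j\lambda_j\Big)\to1 .
\end{equation}

In the reciprocal variables, a step replaces $\vec\lambda$ by the roots $\lambda$ of
\begin{equation}\label{sec}
\eta_0=\frac\kappa\lambda+\sum_j\frac{\eta_j\lambda_j}{\lambda-\lambda_j}.
\end{equation}
Here $\eta_j\in\chi[1,0]$ for $j\ge1$, while $\eta_0\in\chi[a+k,0]$ with $k=K,\dots,1$ in turn. We condition on the $K$ values of $\eta_0$, and write them as $1/\epsilon_k$.

Suppose for the moment that $\kappa=0$. A step then replaces $\vec\lambda$ by the eigenvalues of
$$(I+\epsilon vv^T)^{1/2}\,\mathrm{diag}(\vec\lambda)\,(I+\epsilon vv^T)^{1/2},\qquad v_j=\sqrt{\eta_j},\quad\epsilon=1/\eta_0 .$$
This matrix is linear in $\vec\lambda$. A symmetric convex function of the eigenvalues is a convex function of the matrix \cite{Da57}, so averaging over a step preserves the class of symmetric convex functions. On $A_1=(\sum\lambda_j)^2$ and $A_2=\sum\lambda_j^2$ the average acts by
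$$A_1\mapsto(1+\epsilon)^2A_1+\frac{\epsilon^2}\theta A_2,\qquad A_2\mapsto\epsilon^2A_1+\Big(1+2\epsilon+\frac{\epsilon^2}\theta\Big)A_2 .$$
So the $K$ steps take $A_2$ to $\alpha'A_1+\alpha A_2$, where
$$0\le\alpha\le\prod_{k=1}^K\big(1+2\epsilon_k+(1+1/\theta)\epsilon_k^2\big).$$
The factors are independent, and for large $k$ have mean $1+2/k+O(k^{-2})$. Thus $\alpha/K^2$ is tight.

Let $C=\sup|f''|$. Since $f'^2\le2Cf$, the Hessian of $F$ has norm at most $2C$, in any dimension. So $CA_2\pm F$ are convex. Let $F_K(\vec\lambda;\kappa)$ be the conditional average of $F$ after the $K$ steps. Then $C(\alpha'A_1+\alpha A_2)\pm F_K(\,\cdot\,;0)$ are symmetric and convex. They do not increase when $\vec\lambda$ is replaced by the constant vector $\bar\lambda$ with the same sum, and so
\begin{equation}\label{flat}
|F_K(\vec\lambda;0)-F_K(\bar\lambda;0)|\le C\alpha\sum_j\lambda_j^2 .
\end{equation}

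To restore $\kappa$, append to $\vec\lambda$ a block of $M$ entries equal to $\kappa/M$, and let $M\to\infty$. At each step the block loses one entry. By the law of large numbers its contribution to the sum in (\ref{sec}) tends to $\kappa/\lambda$. The entries remaining in the block do not contribute to $F$, since $f$ vanishes near $0$. The same applies to $\bar\lambda$, which is a single block of total size $S(0)$. So (\ref{flat}) becomes
$$|F_K(\vec\lambda;\kappa)-F_K(\emptyset;S(0))|\le C\alpha\sum_j\lambda_j^2 .$$
The right side tends to zero in probability by (\ref{dust}), and the left side is at most $1$. By Theorem \ref{Trec}, the $K$ steps started from the empty configuration with $\kappa=S(0)$ give the ensemble with symbol $u^Ke^{-u/S(0)}$. This converges to $\Be$, by (\ref{dust}) and \cite{RR09}.
\hfill$\square$

\subsection{Arbitrary sources}

\begin{theorem}\label{Tmain}
Fix $\beta>0$ and $a>-1$. Consider any sequence of ensembles (\ref{pdf}), with arbitrary sizes, variances and sources. Suppose that the normalized averaged characteristic polynomials
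$$\Phi_n(s)=e^{s/t_n}\,\frac{\la\prod_j(s+x_j)\ra}{\la\prod_jx_j\ra}$$
converge locally uniformly to a nonconstant function $\Phi$. Then the eigenvalues converge to a point process $\mathcal X_\Phi$ whose law depends only on $\beta$, $a$ and $\Phi$. Exactly one of the following holds.
\begin{enumerate}
\item[(a)] $\Phi(s)={}_0F_1(a+1;u_*s)$ for some $u_*>0$, and $\mathcal X_\Phi$ is $\Be$ scaled by $1/u_*$.
\item[(b)] $\Phi(s)$ is proportional to $\int_0^\infty u^a\phi(u)\,{}_0F_1(a+1;su)\,du$, with $\phi$ as in (\ref{LPf}). In this case $\Xi$ converges in law, and $\la F\ra$ converges for every $F\in\cQ$.
\end{enumerate}
Every sequence of ensembles has, after scaling, a subsequence satisfying the hypothesis.
\end{theorem}

\noindent{\it Proof.}
The two forms of $\Phi$ come from Proposition \ref{Plim}, and the last sentence from the remark after it.

We begin with (b). Let $\phi_n$ and $\tilde\phi_n$ be two sequences of symbols with the same limit $\Phi$, and let $F\in\cQ$. Take a small $\epsilon>0$ such that $1/\epsilon$ is not an atom of $\lim\sigma_n$. For large $n$ both symbols have the same number $M$ of entries $b_l\le1/\epsilon$, and these entries have the same limits. With $c_l=1/b_l$, write
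$$\phi_n\propto\prod_{l\le M}(u+b_l)\;e^{-\gamma_nu}\prod_{l>M}E_{c_l}(u).$$
Then
$$\sum_{l>M}c_l^2=\int_{b>1/\epsilon}\frac{(1+b)^2}{b^2}\,d\sigma_n,\qquad
\gamma_n=\sum_{l\le M}\frac1{1+b_l}-\frac{\phi_n'(1)}{\phi_n(1)}-\int_{b>1/\epsilon}\frac{1+b}b\,d\sigma_n .$$
By Proposition \ref{Plim}(iii) these have the same limits as the corresponding quantities for $\tilde\phi_n$. The first is bounded by a constant $C_0$ independent of $\epsilon$.

Replace the first $M$ entries of $\tilde\phi_n$ by those of $\phi_n$, one at a time. At each step the symbol with the relevant factor deleted converges pointwise, after normalization, to $\phi(u)/(u+\lim b_l)$. Its measure therefore converges, and Proposition \ref{Pmove} applies. With (\ref{expm}), it shows that these $M$ steps change $\la F\ra$ by $o(1)$.

By Proposition \ref{Plim}(i), after doubling $U$, we have $\phi_n'(U)/\phi_n(U)\le-2/U$ for all $n$. So Proposition \ref{Plind} gives
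$$\limsup_{n\to\infty}|\la F\ra_{\phi_n}-\la F\ra_{\tilde\phi_n}|\le C\epsilon,$$
with $C$ independent of $\epsilon$. Hence the difference tends to zero. Applying this to two subsequences of one sequence shows that $\la F\ra_{\phi_n}$ converges, and the limit depends only on $\Phi$. By (\ref{expm}) the limiting moments determine the joint law of the $q_k$. So $\Xi$ converges in law, and so does the point process.

For (a) we may assume $u_*=1$ by scaling. The idea is to restart the Brownian evolution shortly before the final time, when it has already produced many small eigenvalues. These act as zero entries of a new source. For $0<T<t_n$ put $\vec z=\vec x(t_n-T)$. Given $\vec z$, the final configuration is the ensemble with symbol
$$\psi_n(u)=e^{-Tu}\prod_l(u+b_l),\qquad b_l=z_l/T^2,\quad b_1\le b_2\le\cdots .$$
Let $\hat\nu_n$, $\hat\Phi_n$ and $\hat\ell$ belong to the ensemble of $\vec z$. By (\ref{h}), $\hat\nu_n$ is obtained from $\nu_n$ by reweighting with $\exp(-Tu\,t_n/(t_n-T))$ and dilating by $t_n^2/(t_n-T)^2$. Since $t_n\to\infty$, for fixed $T$ we have $\hat\nu_n\to\delta_1$, and so $\hat\Phi_n(s)\to{}_0F_1(a+1;s)$. Recall that $\log{}_0F_1(a+1;s)\sim2\sqrt s$ as $s\to\infty$. We can thus let $T=T_n\to\infty$ so slowly that $T/t_n\to0$, $\hat\Phi_n(1)$ stays bounded, and $T^{-1}\log\hat\Phi_n(T^2u)\to2\sqrt u$ for each rational $u>0$. Then (\ref{loc}) gives
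\begin{equation}\label{conc}
\frac1T\log\frac{\psi_n(u)}{\psi_n(1)}=\frac{\hat\ell(T^2u)-\hat\ell(T^2)}T-\frac{t_n(u-1)}{t_n-T}\;\longrightarrow\;-(\sqrt u-1)^2
\end{equation}
in probability. Passing to subsequences, we may assume that (\ref{conc}) holds almost surely for all rational $u>0$, and so by concavity for all $u>0$. By dominated convergence it suffices to prove $\la F\ra_{\psi_n}\to\la F\ra_{\Be}$, for $F$ as in (\ref{Lap}) and each deterministic sequence $\psi_n$ with this limit.

Derivatives of concave functions converge, so $T^{-1}\sum_l(u+b_l)^{-1}\to u^{-1/2}$. This forces $b_K\to0$ for each fixed $K$. Indeed, if fewer than $K$ entries were below $\epsilon$ along a subsequence, then
$$\sum_l\frac1{u+b_l}\le\frac Ku+\frac{1+\epsilon}\epsilon\sum_l\frac1{1+b_l}$$
would give $u^{-1/2}\le(1+\epsilon)/\epsilon$ for all $u>0$.

The limit in (\ref{conc}) is unchanged if some of the first $K$ factors of $\psi_n$ are deleted or replaced by $u$. By log-concavity, any sequence of symbols with this limit has measures tending to $\delta_1$. So we can use Proposition \ref{Pmove} to replace $b_1,\dots,b_K$ by $0$ in turn. This changes $\la F\ra$ by $o(1)$, by (\ref{expm}) and the uniform continuity of $F$ on the compact sets $\{q_1\le C\}$. Proposition \ref{Pzero} now completes the proof.
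\hfill$\square$

\medskip
In particular $\Be$ is the limit whenever the weight $u^ae^{-u}\prod_l(u+m_l)$ in (\ref{Fo}) has standard deviation small compared with its mean, and the eigenvalues are multiplied by that mean. No regularity of the source is needed.

\subsection{The critical point}

We now return to (\ref{Pe}).

\begin{corollary}
Let $\beta>0$ and $a>-1$, and let $\vec x(t)$ start from $m_1=\dots=m_p=p$. As $p\to\infty$ the point processes $\sqrt p\,\vec x(1+\tau/\sqrt p)$ converge, jointly for finitely many $\tau\in\mathbb R$. For each $\tau$ the limit is $\mathcal X_\Phi$ with $\phi(u)=e^{\tau u-u^2/2}$, and the averages of $F\in\cQ$ converge with error $O(p^{-1/2})$. The number $N(y)$ of limit points in $[0,y]$ satisfies
$$y^{-2/3}N(y)\to\frac{3\sqrt3}{4\pi}\qquad\text{in probability as }y\to\infty .$$
\end{corollary}

\noindent{\it Proof.}
The scaled ensemble has $t=\sqrt p+\tau$ and $m_l=p^{3/2}$. Its symbol is $e^{-\gamma u}E_c(u)^p$ with
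$$c=p^{-1/2}(1+\tau/\sqrt p)^2,\qquad\gamma=-\tau-\tau^2/\sqrt p .$$
Theorem \ref{Tmain} gives the limit for one $\tau$. Proposition \ref{Plind}, applied to two values of $p$, gives the rate.

The bound (\ref{loc}) passes to the limit by Fatou's lemma. By Laplace's method $\log\Phi(s)\sim\frac32s^{2/3}$. Hence the limiting $\Xi$ has no atom at $0$, and by concavity $y^{1/3}S(ys)\to s^{-1/3}$ in probability. This is the Stieltjes transform of $\frac{\sqrt3}{2\pi}x^{-1/3}dx$, which gives the asymptotics of $N(y)$.

Finally, given the configuration $\vec z$ at $\tau$, the configuration at $\tau+T$ has symbol proportional to $e^{-Tu}\prod_l(T^2u+z_l)/(1+z_l)$. Whenever the measure $\Xi$ of $\vec z$ converges to a limit with no atom at $0$, this symbol converges pointwise. Its limit is $e^{-Tu+o(u)}$ for large $u$, and is determined by the limiting points. By Theorem \ref{Tmain} the conditional laws then converge. Joint convergence follows from the Markov property, by induction on the number of times.
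\hfill$\square$

\medskip
We call this limit the hard edge Pearcey $\beta$-process. By Theorem \ref{Tmain}, its law at a fixed $\tau$ is also the limit for every other sequence of sources with the same limiting $\Phi$. For $\beta=1$ and $a=0$ it gives the joint limit, on the scale $p^{-3/4}$, of the smallest singular values of $X/\sqrt p-I$ with $X$ a real Ginibre matrix.

\subsection{Related work and future problems}

For $\beta=2$ the correlation kernel with a source is known explicitly \cite{DF08}. The Bessel and critical limits were obtained in \cite{KMW09,KMW11}, and finite rank deformations of the critical kernel in \cite{FL16}. For real matrices, Che and Lopatto \cite{CL19} proved relaxation of the least singular value under the Brownian evolution, for sources with a regular density. Cipolloni, Erd\H os and Schr\"oder studied the one point function of the shifted Ginibre ensemble at the critical point \cite{CES20}, and used it to prove edge universality for non-Hermitian matrices \cite{CES21}. The deformations of the hard edge in \cite{RR17} come from spiking the covariance rather than the mean.

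Several of our tools have precedents. The step (\ref{row}) is the random secular equation of Forrester and Rains \cite{FR05}. The multilevel structure in the Gaussian case with a source is studied by Petrov and Xu \cite{PX26}. Lindeberg replacement is familiar in random matrix theory for the entries of the random matrix \cite{TV11}, whereas here it is applied to the deterministic source. Huang and Zhang \cite{HZ24} avoid collisions at the soft edge by evolving the Stieltjes transform in place of the particles, as we do in (\ref{A}). The Laguerre--P\'olya class appears as a state space for random characteristic polynomials in \cite{As22,AL26}. For $a=-1/2$, and in the variable $\sqrt u$, the measures of Proposition \ref{Plim}(iii) are those found by Newman \cite{Ne76} in his study of Fourier transforms with only real zeros.

Two questions remain. We have not proved that distinct $\Phi$ always give distinct processes. The bound (\ref{loc}) separates the limiting laws of $\Xi$ only when the two functions $\log\Phi(s)$ differ by more than $O(\log s)$. Also, $\Be$ is the spectrum of a random differential operator \cite{RR09}, and it would be of interest to find such an operator for the processes of Theorem \ref{Tmain}(b), beginning with the critical one.

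\end{document}
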